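\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Emp}[Thm]{}
\newtheorem{Not}[Thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\fq}{\mathbb{F}_q}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\la}{\lambda}
\newcommand{\ov}{\overline}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title[Hrushovski's theorem on Frobenius graphs]
{An elementary proof of Hrushovski's theorem on correspondences and Frobenius graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove by elementary means Hrushovski's theorem that an irreducible
correspondence with dominant projections meets the graph of every
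sufficiently large power of Frobenius. The tools are a dimension count,
Hensel's lemma and B\'ezout's inequality.
\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

This note contains an elementary proof of a theorem of Hrushovski
\cite[Cor 1.2]{Hr}, in the form stated by Varshavsky \cite[Thm 0.1]{Va}.
For applications of the theorem, see \cite{BS}, \cite{EM} and \cite{Fa}.

Fix a finite field $\fq$ with algebraic closure $\F$. If a scheme $X$ of
finite type over $\F$ is defined over $\fq$, we write $\phi:X\to X$ for its
geometric Frobenius over $\fq$. Given a morphism
$c=(c_1,c_2):C\to X\times X$ and $n\geq1$, put
\[
Z_n(c):=\{z\in C(\F): c_2(z)=\phi^n(c_1(z))\}.
\]
This is the set of $\F$-points of the preimage of the graph of $\phi^n$.

\begin{Thm} \label{T:main}
Let $X$ and $C$ be irreducible schemes of finite type over $\F$, with $X$
defined over $\fq$, and let $c_1,c_2:C\to X$ be dominant morphisms. Then
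$Z_n(c)\neq\emptyset$ for all sufficiently large $n$.
\end{Thm}

Applying the theorem to the non-empty open subsets of $C$, one obtains the
usual consequence.

\begin{Cor}
Under the same hypotheses, $\bigcup_n Z_n(c)$ is dense in $C$.
\end{Cor}

Here is an outline of the argument. Standard reductions allow us to assume
that $X$ and $C$ are integral and affine of the same dimension $d$, that
$c_2$ is \'etale, and that there is an \'etale map $t:X\to\A^d$ defined over
$\fq$. Write $Q=q^n$. We prove that
\begin{equation} \label{Eq:asymp}
|Z_n(c)|=(\deg(c_1)+o(1))\,Q^d \qquad (n\to\infty).
\end{equation}

The inequality ``$\leq$'' in \eqref{Eq:asymp} comes from linear algebra.
Starting from a $\nu$-dimensional space of functions on $X$, we construct
$\nu$ functions on $C$ whose Taylor series have distinct lowest monomials at
almost all points of $Z_n(c)$. We multiply them by functions of degree
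$O(Q)$ which separate these points. This gives about $\nu|Z_n(c)|$ linearly
independent functions in a space of dimension about $\nu\deg(c_1)Q^d$.

Next we consider the weaker equation $t(c_2(z))=t(\phi^n(c_1(z)))$, and show
that it has at least $\deg(t)\deg(c_1)Q^d-O(Q^{d-1})$ solutions. To do this
we deform it to an equation whose solutions are easy to count. Hensel's
lemma shows that a solution which escapes to infinity during the deformation
does so very quickly, and then B\'ezout's inequality shows that few solutions
escape.

Finally, the solution set of the weaker equation is the disjoint union of
the sets $Z_n(c')$ for finitely many correspondences $c'$, one of which is
$c$. The upper bounds for these sets add up to the lower bound for their
union, so each of them is asymptotically attained.

Section 1 describes the equations and proves two lemmas on functions of
bounded degree. Sections 2 and 3 contain the upper and the lower bound, and
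are independent of each other. We combine them in Section 4, and deduce
Theorem \ref{T:main} in Section 5.

Hrushovski's proof uses difference schemes and valued difference fields.
Varshavsky's proof uses a blow-up which makes the boundary locally invariant,
de Jong's alterations, a construction of Pink, the Lefschetz trace formula
and Deligne's purity theorem. Estimates more precise than \eqref{Eq:asymp},
with error term $O(Q^{d-1/2})$, are proved in \cite{Hr} and \cite{ShV}; see
\cite{RK} for a survey and \cite{Sh} for related results. Our argument uses
none of the tools just listed. Nor does it use the Lang--Weil estimate or the
Riemann hypothesis for curves.

We do borrow several ideas. Proving an upper bound with auxiliary functions,
and deducing a lower bound by comparison with a covering of the line, is the
plan of Bombieri's version \cite{Bo} of Stepanov's method for curves. For the
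diagonal of a curve, our auxiliary functions are essentially those of St\"ohr
and Voloch \cite{StV}. Counting dimensions by lowest monomials is familiar
from Okounkov \cite{Ok}. The use of valuations to control solutions under
specialization goes back to \cite{Hr}, and versions of Hensel's lemma which
are uniform in the power of Frobenius appear there and in \cite[\S5]{DH}.
The reductions of Section 5 are of the kind made in \cite{Hr}, \cite{Va} and
\cite{ShV}; in particular, Step 2 is taken from \cite{Va}. For polynomial
self-maps of affine space, Borisov and Sapir \cite{BS} gave an elementary
proof of the density statement.

\section{Equations and functions of bounded degree}

\begin{Not}
A {\em variety} is an integral affine scheme of finite type over $\F$. Points
are $\F$-points, unless stated otherwise. Throughout, $n\geq1$ and $Q:=q^n$.
Constants in $O(\cdot)$ are independent of $n$.
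\end{Not}

\begin{Emp} \label{E:setup}
{\bf Set up.} Let $C$ be a variety of dimension $d\geq1$, with coordinate
ring $A$ and function field $K$. Let $f,h:C\to\A^d$ be morphisms such that
$f$ is dominant and $h$ is \'etale. Put $\deg(f):=[K:\F(f_1,\dots,f_d)]$ and
\[
\psi_i:=f_i^Q-h_i\in A,\qquad
Z_n(f,h):=\{z\in C:\psi_1(z)=\dots=\psi_d(z)=0\}.
\]
Since $d\psi_i=-dh_i$, the map $\psi=(\psi_1,\dots,\psi_d):C\to\A^d$ is
\'etale.
\end{Emp}

\begin{Emp} \label{E:eq}
{\bf The equations.} (a) An \'etale algebra has a presentation with equally
many generators and relations and with invertible Jacobian determinant
\cite[Tag 00U9]{St}. Applying this to $h$, we write
\[
A=\F[x_1,\dots,x_N]/(G_{d+1},\dots,G_N),
\]
where $x_i=h_i$ in $A$ for $i\leq d$, and
$J:=\det(\partial G_i/\partial x_j)_{i,j>d}$ is invertible in $A$. Adjoining
a new variable, together with a relation equating it to a polynomial in the
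old ones, does not change $J$. So we may also assume that $x_{d+i}=f_i$ in
$A$ for $i\leq d$.

Fix an integer $e\geq1$ which bounds the degrees of $G_{d+1},\dots,G_N$ and
of a polynomial representing $J^{-1}$. None of these data depends on $n$.

(b) For $i\leq d$, put $G_i:=x_{d+i}^Q-x_i$. Then $Z_n(f,h)$ is the set of
common zeros of $G_1,\dots,G_N$ in $\A^N$. The Jacobian determinant of this
system is $(-1)^dJ$, {\em whatever the value of $n$}.

(c) Let $A_m\subset A$ be the image of the space of polynomials of degree at
most $m$. Let $P_r\subset A$ be the span of the monomials
$f_1^{\alpha_1}\cdots f_d^{\alpha_d}$ with $0\leq\alpha_i<r$, and let
$A_mP_r$ be the span of the products of elements of $A_m$ and $P_r$.
\end{Emp}

The first lemma is the classical interpolation by B\'ezoutians.

\begin{Lem} \label{L:interp}
(a) For every $z\in Z_n(f,h)$ there is a function $u_z\in A_{NeQ}$ which is
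non-zero at $z$ and vanishes at all other points of $Z_n(f,h)$. In
particular, $Z_n(f,h)$ is finite.

(b) A fixed non-zero $a\in A$ vanishes at $O(Q^{d-1})$ points of $Z_n(f,h)$.
\end{Lem}

\begin{proof}
(a) Write $G_i=\sum_jB_{ij}(x)(x_j-z_j)$ with $\deg B_{ij}<\deg G_i\leq eQ$,
and put $u_z:=\det(B_{ij})$. The matrix $B(z)$ is the Jacobian matrix of the
system at $z$, so $u_z(z)\neq0$. If $z'\neq z$ is another solution, then
$B(z')(z'-z)=0$, so $u_z(z')=0$. The functions $u_z$ are therefore linearly
independent elements of the finite-dimensional space $A_{NeQ}$.

(b) The functions $u_z$ with $a(z)=0$ remain linearly independent in $A/(a)$.
This ring has Krull dimension less than $d$, so by the theory of the Hilbert
polynomial the image of $A_m$ in it has dimension $O(m^{d-1})$.
\end{proof}

\begin{Lem} \label{L:growth}
There is an integer $\mu\geq0$ such that for all $m\geq0$ and $r\geq1$ we
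have $\dim A_mP_r\leq\deg(f)(r+\mu m)^d$.
\end{Lem}

\begin{proof}
Choose a basis $\{\varepsilon_l\}$ of $K$ over $\F(f_1,\dots,f_d)$ with
$\varepsilon_1=1$. Clearing denominators, we find a non-zero
$w\in\F[f_1,\dots,f_d]$ such that the matrices of multiplication by
$w,wx_1,\dots,wx_N$ have entries in $\F[f_1,\dots,f_d]$. Let $\mu$ bound the
degrees of these entries. The space $w^mA_m$ is spanned by products of $m$
factors taken from $w,wx_1,\dots,wx_N$. Hence
$w^mA_mP_r\subset\bigoplus_lP_{r+\mu m}\,\varepsilon_l$, and the right-hand
side has dimension $\deg(f)(r+\mu m)^d$.
\end{proof}

\section{The upper bound}

\begin{Emp} \label{E:adm}
{\bf Set up.} Let $X=\Spec R$ be a variety of dimension $d\geq1$, and let
$t=(t_1,\dots,t_d):X\to\A^d$ be an \'etale morphism, with $X$ and $t$ defined
over $\fq$. We call $c:C\to X\times X$ {\em admissible} if $C$ is a variety,
$c_1$ is dominant and $c_2$ is \'etale.

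For admissible $c$, the maps $f:=t\circ c_1$ and $h:=t\circ c_2$ are as in
\ref{E:setup}, and we use the notation of Section 1. We have
$\deg(f)=\deg(t)\deg(c_1)$ and $(\phi^n\circ c_1)^*t_i=f_i^Q$. The latter
equality shows that $Z_n(c)\subset Z_n(f,h)$.
\end{Emp}

\begin{Emp} \label{E:taylor}
{\bf Taylor expansion along $c_2$.} Fix an admissible $c$. Tensor products
below are over $\F$.

(a) Since $t$ is \'etale, it has the following lifting property. Let $B$ be
an $\F$-algebra which is complete with respect to an ideal $I$. Given a
homomorphism $R\to B/I$, and lifts $b_i\in B$ of the images of the $t_i$,
there is a unique lift $R\to B$ which sends $t_i$ to $b_i$.

In particular, $c_2^*:R\to A$ lifts to a homomorphism
$R\to A[[\tau]]=A[[\tau_1,\dots,\tau_d]]$ with $t_i\mapsto h_i+\tau_i$. We
extend it by linearity to
\[
T:A\otimes R\to A[[\tau]]\quad\text{and}\quad T_K:K\otimes R\to K[[\tau]].
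\]

(b) The map $T_K$ is injective. Indeed, $K\otimes R$ is a domain, because
$\F$ is algebraically closed, and it is algebraic over $K[t_1,\dots,t_d]$.
So each of its non-zero ideals contains a non-zero element of
$K[t_1,\dots,t_d]$. But $T_K$ is injective on this subring.

(c) Order the monomials $\tau^\alpha$ by degree, and lexicographically within
each degree. Let $V\subset R$ be a subspace of finite dimension $\nu$. By (b)
and Gaussian elimination, $K\otimes V$ has a $K$-basis whose images under
$T_K$ have distinct lowest monomials. After clearing denominators we obtain
$\sigma_1,\dots,\sigma_\nu\in A\otimes V$ such that
\begin{equation} \label{Eq:lowest}
T(\sigma_i)=a_i\tau^{\alpha_i}+\text{higher monomials},
\end{equation}
where $0\neq a_i\in A$ and $\tau^{\alpha_1}<\dots<\tau^{\alpha_\nu}$. These
choices do not involve $n$.

(d) Let $\theta_n:A\otimes R\to A$ be the $A$-algebra homomorphism which
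extends $(\phi^n\circ c_1)^*:R\to A$. Put $g_i:=\theta_n(\sigma_i)$, and let
$Z'_n$ be the set of $z\in Z_n(c)$ at which $a_1\cdots a_\nu$ does not vanish.
\end{Emp}

\begin{Lem} \label{L:indep}
The functions $u_zg_i\in A$, where $z\in Z'_n$ and $1\leq i\leq\nu$, are
linearly independent over $\F$.
\end{Lem}

\begin{proof}
Let $z\in Z'_n$. Since $\psi$ is \'etale and $\psi(z)=0$, the completed local
ring of $C$ at $z$ is $\F[[\psi_1,\dots,\psi_d]]$. Consider two $A$-algebra
homomorphisms from $A\otimes R$ to this ring: the map $\theta_n$, and the map
$T$ followed by the substitution $\tau_j\mapsto\psi_j$. Both send $t_j$ to
$f_j^Q=h_j+\psi_j$. They agree modulo the maximal ideal, because
$\phi^n(c_1(z))=c_2(z)$. By the uniqueness in \ref{E:taylor}(a), they are
equal. So \eqref{Eq:lowest} implies that the expansion of $g_i$ at $z$ is
\[
g_i=a_i(z)\psi^{\alpha_i}+\text{higher monomials in }\psi.
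\]

Now suppose that $\sum_{z',j}\beta_{z',j}u_{z'}g_j=0$ with
$\beta_{z',j}\in\F$ not all zero. Choose $(z,i)$ with $\beta_{z,i}\neq0$ and
$i$ minimal, and expand the sum at $z$. The terms with $j>i$ do not involve
the monomial $\psi^{\alpha_i}$, so its coefficient is
\[
\sum_{z'}\beta_{z',i}u_{z'}(z)a_i(z)=\beta_{z,i}u_z(z)a_i(z)\neq0.
\]
This is a contradiction.
\end{proof}

\begin{Prop} \label{P:upper}
For every admissible $c$ we have $|Z_n(c)|\leq(\deg(c_1)+o(1))Q^d$.
\end{Prop}

\begin{proof}
Put $D:=\deg(t)$. Choose $\eta_1,\dots,\eta_D\in R$, defined over $\fq$,
which form a basis of $\F(X)$ over $\F(t_1,\dots,t_d)$. Choose $\gamma$ such
that all $c_1^*\eta_j$ lie in $A_\gamma$, and put $\rho:=\mu(Ne+\gamma+1)$.

Fix an integer $b\geq1$. We apply \ref{E:taylor} to the space $V$ spanned by
the functions $\eta_jt^\alpha$, where every exponent in $\alpha$ is less than
$b$. It has dimension $\nu=Db^d$, and
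\[
\theta_n(1\otimes\eta_jt^\alpha)=(c_1^*\eta_j)^Qf^{Q\alpha}\in A_{\gamma Q}P_{bQ}.
\]
For large $n$, all the $\sigma_i$ lie in $A_Q\otimes V$. Then all the products
$u_zg_i$ lie in $A_{(Ne+\gamma+1)Q}P_{bQ}$, and Lemmas \ref{L:indep} and
\ref{L:growth} give
\[
|Z'_n|\cdot Db^d\leq D\deg(c_1)(bQ+\rho Q)^d.
\]
By Lemma \ref{L:interp}(b), we have $|Z_n(c)|=|Z'_n|+O(Q^{d-1})$, where the
constant may depend on $b$. Therefore
\[
\limsup_{n\to\infty}\,|Z_n(c)|/Q^d\leq\deg(c_1)(1+\rho/b)^d.
\]
As $\rho$ does not depend on $b$, it remains to let $b$ tend to infinity.
\end{proof}

\section{The lower bound for affine space}

In this section we are in the situation of \ref{E:setup} and \ref{E:eq}.

\begin{Emp} \label{E:hensel}
{\bf Hensel's lemma.} Let $\cO:=\F[[s]]$, and let $v$ be the valuation of
$\F((s))$. Let $\Phi=(\Phi_1,\dots,\Phi_N)$ be polynomials in
$\cO[y_1,\dots,y_N]$ whose Jacobian matrix $M$ at $y=0$ has determinant
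$\delta\neq0$. {\em If $v(\Phi_i(0))>2v(\delta)$ for all $i$, then $\Phi$ has
a zero in $\cO^N$.}

We recall the proof. Write $\Phi(\delta y)=\Phi(0)+\delta My+\delta^2H(y)$,
where $H$ has coefficients in $\cO$ and no terms of degree less than two. Let
$M'$ be the adjugate of $M$. The map
$y\mapsto-M'(\delta^{-2}\Phi(0)+H(y))$ is a contraction of $(s\cO)^N$, and its
fixed point satisfies $\Phi(\delta y)=0$.
\end{Emp}

The next lemma says that the equations $\psi_i=0$ have no good approximate
solutions near infinity. The point is that the bound does not depend on $n$.

\begin{Lem} \label{L:infty}
Let $\xi=(\xi_1,\dots,\xi_N)$ be an $\F((s))$-point of $C$ such that
$m:=-\min_jv(\xi_j)$ is positive. Then $v(\psi_i(\xi))\leq2Nem$ for some $i$.
\end{Lem}

\begin{proof}
Suppose that $v(\psi_i(\xi))>2Nem$ for all $i$. Put
\[
\Phi_i(y):=
\begin{cases}
G_i(\xi+y)=\psi_i(\xi)+y_{d+i}^Q-y_i, & i\leq d,\\
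s^{em}G_i(\xi+y), & i>d.
\end{cases}
\]
These polynomials have coefficients in $\cO$, and $\Phi_i(0)=0$ for $i>d$.
Their Jacobian determinant at $0$ is $\delta=\pm s^{(N-d)em}J(\xi)$. By the
choice of $e$ we have $v(J(\xi)^{-1})\geq-em$, so
$v(\delta)\leq(N-d+1)em\leq Nem$.

By \ref{E:hensel}, there is $y\in\cO^N$ such that $\xi+y$ is a common zero of
$G_1,\dots,G_N$. These equations define a finite $\F$-scheme, by Lemma
\ref{L:interp}(a). So the coordinates of $\xi+y$ are algebraic over $\F$, and
hence lie in $\F$. Thus $\xi\in\cO^N$, contrary to the assumption $m>0$.
\end{proof}

\begin{Prop} \label{P:lower}
We have $|Z_n(f,h)|\geq\deg(f)Q^d-O(Q^{d-1})$.
\end{Prop}

\begin{proof}
{\bf Step 1. The deformation.} Choose a point $a\in\A^d$ such that $f$ is
finite and flat over a neighborhood of $a$. Let $\la$ be the coordinate on
$\A^1$, and let $Y\subset C\times\A^1$ be the closed subscheme given by
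\begin{equation} \label{Eq:Y}
\psi_i=\la^Q(a_i^Q-h_i),\qquad i=1,\dots,d.
\end{equation}
These equations can also be written as
\[
(f_i-a_i)^Q=(1-\la)^Q(h_i-a_i^Q).
\]
The fiber of $\la:Y\to\A^1$ over $0$ is $Z_n(f,h)$. The fiber over $1$ is the
preimage under $f$ of a scheme of length $Q^d$ supported at $a$, so it has
length $\deg(f)Q^d$. The differential of the $i$-th equation is
$\pm(1-\la)^Qdh_i$, so $Y$ is \'etale over $\A^1\smallsetminus\{1\}$.

In particular, all fibers of $\la$ are finite, and $\dim Y\leq1$. Since $Y$ is
cut out by $d$ equations in a smooth variety of dimension $d+1$, it is
Cohen--Macaulay of pure dimension one. It is smooth outside a finite set,
hence reduced, and $\la$ is non-constant on each of its components.

{\bf Step 2. The zeros of $\la$.} Let $\widetilde{Y}$ be the normalization of
$Y$, and let $\ov{Y}$ be the smooth projective completion of $\widetilde{Y}$,
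which may be disconnected. The function $\la-1$ is not a zero divisor in
$\F[Y]$ or in $\F[\widetilde{Y}]$, and $\F[\widetilde{Y}]/\F[Y]$ is
finite-dimensional. By the snake lemma,
\[
\dim\F[\widetilde{Y}]/(\la-1)=\dim\F[Y]/(\la-1)=\deg(f)Q^d.
\]
So $\la-1$ has at least $\deg(f)Q^d$ zeros on $\ov{Y}$, counted with
multiplicities. The same is true of $\la$, which has the same poles.

The zeros of $\la$ in $\widetilde{Y}$ are simple and correspond bijectively to
the points of $Z_n(f,h)$, because $Y$ is \'etale over $0$. Let $S$ be the set
of zeros of $\la$ in $\ov{Y}\smallsetminus\widetilde{Y}$, and let $v_w$ be the
order of vanishing at $w\in S$. Then
\begin{equation} \label{Eq:loss}
|Z_n(f,h)|\geq\deg(f)Q^d-\sum_{w\in S}v_w(\la).
\end{equation}

{\bf Step 3. The zeros at infinity.} Let $w\in S$. Since $Y$ is closed in
$\A^{N+1}$ and $\la$ is regular at $w$, the number $m_w:=-\min_jv_w(x_j)$ is
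positive. Expanding the $x_j$ in a local parameter at $w$, we get an
$\F((s))$-point of $C$. By \eqref{Eq:Y}, we have
$v_w(\psi_i)\geq Qv_w(\la)-m_w$ for all $i$. So Lemma \ref{L:infty} gives
\begin{equation} \label{Eq:fast}
Q\,v_w(\la)\leq(2Ne+1)\,m_w.
\end{equation}

Now $m_w$ is the multiplicity at $w$ of the pullback of the hyperplane at
infinity under $\ov{Y}\to\mathbb{P}^{N+1}$. Hence $\sum_{w\in S}m_w$ is at
most the degree of the projective closure of $Y$. B\'ezout's inequality
\cite[Example 12.3.1]{Fu} says that the sum of the degrees of the irreducible
components of an intersection of hypersurfaces is at most the product of the
degrees of the hypersurfaces. As $Y\subset\A^{N+1}$ is given by $N-d$
equations of degree at most $e$ and $d$ equations of degree $Q+1$, we get
$\sum_{w\in S}m_w\leq e^{N-d}(Q+1)^d$.

By \eqref{Eq:fast}, it follows that $\sum_{w\in S}v_w(\la)=O(Q^{d-1})$.
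Together with \eqref{Eq:loss}, this proves the proposition.
\end{proof}

\section{The asymptotic formula}

\begin{Thm} \label{T:count}
In the situation of \ref{E:adm}, every admissible $c$ satisfies
$|Z_n(c)|=(\deg(c_1)+o(1))Q^d$.
\end{Thm}

\begin{proof}
Consider the fiber product
\[
W:=\{(z,x)\in C\times X: h(z)=t(x)\}.
\]
Both projections $\pr_C$ and $\pr_X$ of $W$ are \'etale. So $W$ is smooth and
affine, and its connected components $W_0,\dots,W_r$ are varieties. The map
$z\mapsto(z,c_2(z))$ is a section of the separated \'etale morphism $\pr_C$,
so it identifies $C$ with one of the components, say $W_0$.

Let $c^{[j]}:W_j\to X\times X$ be the restriction of $(c_1\circ\pr_C,\pr_X)$.
Each $c^{[j]}$ is admissible, and $c^{[0]}$ is identified with $c$. Since $h$
is dominant, the degrees of the maps $W_j\to C$ add up to $\deg(t)$. Thus
\[
\sum_{j=0}^r\deg(c_1^{[j]})=\deg(t)\deg(c_1)=\deg(f).
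\]

A point $z\in C$ belongs to $Z_n(f,h)$ if and only if $(z,\phi^n(c_1(z)))$
belongs to $W$. Hence $z\mapsto(z,\phi^n(c_1(z)))$ is a bijection from
$Z_n(f,h)$ onto the disjoint union of the sets $Z_n(c^{[j]})$. Applying
Proposition \ref{P:lower} to $(f,h)$, and Proposition \ref{P:upper} to
$c^{[1]},\dots,c^{[r]}$, we obtain
\begin{align*}
|Z_n(c)|&=|Z_n(f,h)|-\sum_{j=1}^r|Z_n(c^{[j]})|\\
&\geq\Big(\deg(f)-\sum_{j=1}^r\deg(c_1^{[j]})-o(1)\Big)Q^d
=(\deg(c_1)-o(1))Q^d.
\end{align*}
The opposite inequality is Proposition \ref{P:upper} for $c$.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{T:main}]
We reduce the assertion to Theorem \ref{T:count} in four steps.

{\bf Step 1.} We may assume that $X$ and $C$ are varieties.

Passing to the reduced schemes does not change $Z_n(c)$, and
$X_{\mathrm{red}}$ is defined over $\fq$, because $\fq$ is perfect. Next, we
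may replace $X$ by any non-empty affine open subset $U$ defined over $\fq$,
and $C$ by a non-empty affine open subset of $c_1^{-1}(U)\cap c_2^{-1}(U)$.
The maps $c_i$ remain dominant, and $Z_n(c)$ can only become smaller.

{\bf Step 2.} We may assume that $\dim C=\dim X=:d$.

Put $r:=\dim C-\dim X$. For $i=1,2$, choose $r$ regular functions on $C$ which
form a transcendence basis of $\F(C)$ over $c_i^*\F(X)$. Together with $c_i$
they define a dominant map $c'_i:C\to X\times\A^r$. Since
$Z_n(c')\subset Z_n(c)$, we may replace $X$ by $X\times\A^r$ and $c$ by $c'$.

{\bf Step 3.} We may assume that $X$ is as in \ref{E:adm}.

If $d=0$, then $X$ and $C$ are points and there is nothing to prove. Otherwise,
the function field of the model of $X$ over the perfect field $\fq$ has a
separating transcendence basis $t_1,\dots,t_d$. It defines an \'etale map
$U\to\A^d$ on a non-empty affine open subset $U\subset X$ defined over $\fq$.
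We shrink $X$ and $C$ as in Step 1.

{\bf Step 4.} We make $c_2$ \'etale.

Write $X=\Spec R$, $C=\Spec A$ and $K=\F(C)$. Let $L$ be the separable closure
of $c_2^*\F(X)$ in $K$. As $K/L$ is finite and purely inseparable, there is
$m\geq0$ such that $K^{q^m}\subset L$. Since $\F$ is perfect and $R$ is
spanned by functions defined over $\fq$, we have
$(\phi^m\circ c_1)^*R\subset K^{q^m}\subset L$.

Let $C'$ be the spectrum of the subalgebra of $A$ generated by
$(\phi^m\circ c_1)^*R$ and $c_2^*R$. Then $(\phi^m\circ c_1,c_2)$ factors as
\[
C\overset{\pi}{\longrightarrow}C'\overset{c'}{\longrightarrow}X\times X,
\]
where $\pi$, $c'_1$ and $c'_2$ are dominant. Since $\F(C')\subset L$, the map
$c'_2$ is generically \'etale. So there is a non-empty affine open subset
$C''\subset C'$ which is contained in $\pi(C)$ and on which $c'_2$ is \'etale.
The restriction $c''$ of $c'$ to $C''$ is admissible.

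By Theorem \ref{T:count}, the set $Z_n(c'')$ is non-empty for all sufficiently
large $n$. Each of its points has the form $\pi(z)$ with $z\in C(\F)$, and then
$c_2(z)=\phi^{n+m}(c_1(z))$. Hence $Z_{n+m}(c)\neq\emptyset$ for all
sufficiently large $n$.
\end{proof}

\begin{thebibliography}{ShV}

\bibitem[Bo]{Bo}
E. Bombieri, {\em Counting points on curves over finite fields (d'apr\`es
S.~A. Stepanov)}, S\'eminaire Bourbaki, Exp. 430, Lecture Notes in Math. 383,
Springer, 1974, 234--241.

\bibitem[BS]{BS}
A. Borisov and M. Sapir, {\em Polynomial maps over finite fields and residual
finiteness of mapping tori of group endomorphisms}, Invent. Math. {\bf 160}
(2005), 341--356.

\bibitem[DH]{DH}
Y. Dor and E. Hrushovski, {\em Specialization of difference equations and high
Frobenius powers}, arXiv:2212.05366.

\bibitem[EM]{EM}
H. Esnault and V. Mehta, {\em Simply connected projective manifolds in
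characteristic $p>0$ have no nontrivial stratified bundles}, Invent. Math.
{\bf 181} (2010), 449--465.

\bibitem[Fa]{Fa}
N. Fakhruddin, {\em Questions on self maps of algebraic varieties},
J. Ramanujan Math. Soc. {\bf 18} (2003), 109--122.

\bibitem[Fu]{Fu}
W. Fulton, {\em Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Hr]{Hr}
E. Hrushovski, {\em The elementary theory of the Frobenius automorphisms},
arXiv:math/0406514.

\bibitem[Ok]{Ok}
A. Okounkov, {\em Brunn--Minkowski inequality for multiplicities}, Invent.
Math. {\bf 125} (1996), 405--411.

\bibitem[RK]{RK}
S. Rideau-Kikuchi, {\em Sur un th\'eor\`eme de Lang--Weil tordu, d'apr\`es
E.~Hrushovski, K.~V. Shuddhodan et Y.~Varshavsky}, S\'eminaire Bourbaki,
Exp. 1200, arXiv:2308.16132.

\bibitem[Sh]{Sh}
K. V. Shuddhodan, {\em The (non-uniform) Hrushovski--Lang--Weil estimates},
arXiv:1901.02827.

\bibitem[ShV]{ShV}
K. V. Shuddhodan and Y. Varshavsky, {\em The Hrushovski--Lang--Weil
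estimates}, arXiv:2106.10682.

\bibitem[St]{St}
The Stacks Project Authors, {\em The Stacks project},
\texttt{stacks.math.columbia.edu}.

\bibitem[StV]{StV}
K.-O. St\"ohr and J. F. Voloch, {\em Weierstrass points and curves over finite
fields}, Proc. London Math. Soc. (3) {\bf 52} (1986), 1--19.

\bibitem[Va]{Va}
Y. Varshavsky, {\em Intersection of a correspondence with a graph of
Frobenius}, J. Algebraic Geom. {\bf 27} (2018), 1--20; arXiv:1405.6381.

\end{thebibliography}

\end{document}
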